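\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\diiv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\theoremstyle{definition}
\newtheorem{Assumption}{Assumption}[section]

\begin{document}
\title{Localization of All High Frequency Acoustic Waves in Media with a
Continuum of Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the acoustic wave equation in dimension $d\ge2$ with rough density and
bulk modulus. Numerical homogenization of this equation discards the high
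frequencies, on the grounds that they should be localized. We prove that such
complete localization occurs at arbitrarily small contrast, and we find its
optimal rate. There is a small continuous periodic function whose addition to the
squared slowness of any H\"older continuous isotropic medium, together with an
arbitrarily weak random field of finite range, almost surely localizes every mode
of high frequency. In $\R^d$ the spectrum is then pure point on a half-line. In a
bounded convex domain, media in which all modes of frequency $\omega$ decay at the
exponential rate $\gamma(\omega)$ exist if and only if
$\int^\infty\gamma(\omega)\omega^{-2}d\omega<\infty$. As a consequence, we obtain
media in which finitely many modes describe the large scale transport of energy,
for all finite energy data and for all times.
\end{abstract}

\section{Introduction and main results}

Let $d\ge2$ and let $\Omega$ be a bounded domain of $\R^d$ or the whole space. We
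are concerned with the acoustic wave equation
\begin{equation}\label{wave}
\begin{cases}
K^{-1}(x)\partial_t^2u=\diiv(a(x)\nabla u)&\text{in }\Omega\times\R,\\
u=0&\text{on }\partial\Omega\times\R.
\end{cases}
\end{equation}
A \emph{medium} is a pair of measurable coefficients, a symmetric matrix $a$ and a
scalar $K$, both bounded above and below by positive constants. Here $u$ is the
pressure, $a^{-1}$ the density and $K$ the bulk modulus. When $a$ is scalar we
write $K^{-1}=as$, so that $s$ is the squared slowness and $s^{-1/2}$ is the speed
of sound. The operator $\LL:=-K\diiv a\nabla$ is self-adjoint in
$L^2(\Omega,K^{-1}dx)$. A \emph{mode of frequency $\omega$} is an eigenfunction of
$\LL$ with eigenvalue $\omega^2$.

Owhadi and Zhang \cite{OZ} showed that \eqref{wave} can be solved on a coarse mesh
without scale separation, under a Cordes type condition and for well prepared data.
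Later methods dispense with that condition; see \cite{AH} and the survey
\cite{AHs}. No coarse space can follow all finite energy data in the energy norm,
because the high frequencies are not damped. The justification offered in
\cite{OZ} for ignoring them is physical: in a very heterogeneous medium the high
modes should be localized, and then they carry no energy over large distances. This
is the picture of a mobility edge for sound, with localized states at all
frequencies above it \cite{JSS}. It fails for smooth media, where high frequency
energy follows rays. We ask whether a continuum of scales can make it true, and how
strong the localization can be.

Waves in one dimensional and in randomly layered media are well understood
\cite{SS,FGPS}. In dimension $d\ge2$, Anderson localization of acoustic waves was
proved by Figotin and Klein \cite{FK}, and extended in \cite{St98,KK}. These
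theorems assume a periodic medium with a spectral gap, and give localization in
bounded intervals of frequencies created inside the gap. At high frequency, Castro
and Zuazua \cite{CZ} constructed H\"older continuous media with a sparse sequence
of concentrating quasimodes, passing from one to several dimensions by separation
of variables. At low frequency, homogenization bounds localization lengths from
below \cite{DG}. We know of no earlier theorem, for $d\ge2$, which localizes all
high frequencies in a random medium with bounded contrast and finite range of
dependence.

We prove such a theorem near every H\"older continuous isotropic medium. The
localization length can be as short as $(\log\omega)^{1+\epsilon}$ wavelengths. We
also prove that in a bounded domain no medium, whatever its contrast, localizes all
of its modes within $O(\log\omega)$ wavelengths. The dividing line is an integral
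condition on the decay rate.

The construction superposes $d$ layered structures, each with its own thin layers
for every band of frequencies. The full equation does not separate. It is however
very close to a separable equation on a box of a few localization lengths, and we
show that resonances of these separable equations are rare, uniformly in the
frequency and in the background. This is enough to start a multiscale analysis in
every frequency band.

Several tools are borrowed. The growth of random matrix products is obtained by
the unitary representation method of Furstenberg \cite{Fu}, in the quantitative
spirit of \cite{SVW}. The Wegner estimate follows Stollmann \cite{St00}. The
induction on scales is that of Fr\"ohlich and Spencer \cite{FS} and von Dreifus and
Klein \cite{DK}, in the fixed energy form of \cite{ETV,Ch}. We prove the versions
we need, since their dependence on the frequency matters.

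Section \ref{s2} states the results and Section \ref{s3} proves them. Section
\ref{s4} contains examples, and Section \ref{s5} lists what remains open.

\section{Main Results}\label{s2}

A \emph{rate} is a nondecreasing function $\gamma:[0,\infty)\to[0,\infty)$ with
$\gamma(\omega)/\log\omega\to\infty$. A medium in a bounded domain $\Omega$ is
\emph{$\gamma$-localized} if there is a constant $C$ such that every mode $u$, of
any frequency $\omega$, has a center $x_u\in\bar\Omega$ for which
\begin{equation}\label{loc}
\|u\|_{L^2(\Omega\cap\{|x-x_u|\ge r\})}\le
C(1+\omega)^Ce^{-\gamma(\omega)r}\|u\|_{L^2(\Omega)}\qquad\text{for all }r>0.
\end{equation}

\subsection{Localization Phenomena}

\begin{Condition}\label{cond}
The rate $\gamma$ satisfies
$\displaystyle\int_1^\infty\frac{\gamma(\omega)}{\omega^2}\,d\omega<\infty$.
\end{Condition}

Let $\varphi(x):=\prod_i(1-|x_i|)_+$, and let $\zeta_{k,m}$ be independent and
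uniform on $[0,1]$. For $\beta>0$ define
\begin{equation}\label{W}
W(x):=(1-2^{-\beta})\sum_{k\ge0}2^{-\beta k}\sum_{m\in\Z^d}
\zeta_{k,m}\,\varphi(2^kx-m).
\end{equation}
This field takes values in $[0,1]$, is $\Z^d$-stationary and has finite range of
dependence. For $\alpha<\min(\beta,1)$ its $C^\alpha$ norm has a deterministic
bound.

\begin{Assumption}\label{ass}
The scalar functions $a$ and $s_0$ are uniformly H\"older continuous on $\Omega$,
with some positive exponent. They are bounded above and below by positive
constants, and $s_0\le s_{\max}$.
\end{Assumption}

\begin{Theorem}\label{thm1}
Let $\gamma$ satisfy Condition \ref{cond}, and let $\delta\in(0,1]$ and
$s_{\max}>0$. There is a continuous $\Z^d$-periodic function $B$, with
$0\le B\le\delta$, that has the following property. For all $a,s_0$ satisfying
Assumption \ref{ass}, all $\beta>0$ and all $\varepsilon\in(0,1]$, consider the
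medium
\[
K^{-1}=as,\qquad s=s_0+B+\varepsilon W.
\]
\begin{enumerate}
\item[(i)] If $\Omega=(0,1)^d$, this medium is almost surely $\gamma$-localized.
\item[(ii)] If $\Omega=\R^d$, there is a deterministic $\omega_*$ such that, almost
surely, the spectrum of $\LL$ in $[\omega_*^2,\infty)$ is pure point and every mode
of frequency $\omega\ge\omega_*$ satisfies
\[
\limsup_{|x|\to\infty}\frac1{|x|}\log\|u\|_{L^2(x+(0,1)^d)}\le-\gamma(\omega).
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
The function $B$ is deterministic and depends only on $d,\gamma,\delta,s_{\max}$.
One choice serves all backgrounds, which need not be periodic or stationary.
\end{Remark}

\subsection{The Optimal Rate}

\begin{Theorem}\label{thm2}
Let $\Omega$ be a bounded convex domain and $\gamma$ a rate. There exists a
$\gamma$-localized medium in $\Omega$ if and only if Condition \ref{cond} holds.
The condition is necessary in every bounded connected open set.
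\end{Theorem}

\begin{Remark}
Necessity is proved for all bounded measurable media, including anisotropic ones of
high contrast. In a cube, therefore, they achieve no rate that a continuous
isotropic medium of small contrast cannot achieve.
\end{Remark}

\subsection{Homogenization for All Times}

For a real finite energy solution $u$ of \eqref{wave} and a Lipschitz function
$\phi$ on $\R^d$, write
\[
E_\phi[u](t):=\int_\Omega\phi\,\big(K^{-1}(\partial_tu)^2+
a\nabla u\cdot\nabla u\big)\,dx.
\]
The total energy $E_1[u]$ is constant. Given $\omega_c\ge2$, split
$u=u^{\rm lo}+u^{\rm hi}$ into the modes with $\omega<\omega_c$ and those with
$\omega\ge\omega_c$. The part $u^{\rm lo}$ solves a system of at most
$C\omega_c^d$ ordinary differential equations.

\begin{Theorem}\label{thm3}
Suppose that a medium in a bounded domain is $\gamma$-localized, with
$\gamma(\omega)=\omega/\log^2\omega$ for large $\omega$. Then for all
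$u,\phi,\omega_c$ as above,
\[
\sup_{t\in\R}\Big|E_\phi[u](t)-E_\phi[u^{\rm lo}](t)-E_\phi[u^{\rm hi}](0)\Big|
\le C\,\frac{\log^3\omega_c}{\omega_c}\,\|\nabla\phi\|_{L^\infty}E_1[u].
\]
The constant $C$ depends only on the domain and the medium.
\end{Theorem}

\begin{Remark}
At resolution $h$ we have $\|\nabla\phi\|_{L^\infty}\le h^{-1}$. Taking
$\omega_c=h^{-1}|\log h|^4$, we see that $O(h^{-d}|\log h|^{4d})$ modes account for
the motion of energy at that resolution, up to $o(1)$ of the total. No smoothness
of the data is required. For constant coefficients a single wave packet makes the
left side comparable to $E_1[u]$, however large $\omega_c$ is.
\end{Remark}

\section{Proofs}\label{s3}

We take the three theorems in turn. Norms without subscript are $L^2(dx)$ norms or
the corresponding operator norms. We write $\|u\|_U:=\|u\|_{L^2(U)}$, and $\chi_U$
for the indicator of $U$.

\subsection{Localization Phenomena: Proof of Theorem \ref{thm1}}

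\paragraph*{One dimensional estimates}
A \emph{block} is an interval $[t_0,t_0+3]$ carrying two \emph{bumps}
$\psi_1,\psi_2$. These take values in $[0,1]$, have integral at least $1/2$, and
are supported in $[t_0,t_0+1]$ and $[t_0+2,t_0+3]$ respectively. Transfer matrices
of $y''+Vy=0$ act on $(y,y')$ and lie in $SL(2,\R)$.

\begin{Lemma}\label{growth}
There are absolute constants $v,c_0\in(0,1/2]$ with the following property. Let the
interval $J$ contain $M$ disjoint blocks, let $|V_0|\le v$ be deterministic, and
let $0<\eta\le v$. Put $V=V_0+\eta\sum\xi_\psi\psi$, where the sum runs over the
$2M$ bumps and the $\xi_\psi$ are independent and uniform on $\{0,1\}$. Then the
transfer matrix $T$ across $J$ satisfies $\EE\|T\|^{-1}\le e^{-c_0\eta^2M}$.
\end{Lemma}

\begin{proof}
Consider one block, say $[0,3]$. Let $\Phi(t)$ be the transfer matrix of $V_0$ from
$0$ to $t$, and let $y_Z(t)$ be the first component of $\Phi(t)Z$. Define
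$Q_i(Z):=\int\psi_iy_Z^2\,dt$, and write $Q_i(\theta)$ for the value at
$(\cos\theta,\sin\theta)$. By variation of constants the transfer matrix of the
block is $\Phi(3)A_2^{\xi_2}A_1^{\xi_1}$, where $A_i\in SL(2,\R)$ acts on angles by
\[
\theta\mapsto\theta-\eta Q_i(\theta)+O(\eta^2).
\]

Let $Z_1=(-1/2,1)$ and $Z_2=(-5/2,1)$. For small $v$, the solutions $y_{Z_1}$ and
$y_{Z_2}$ are close to $t-1/2$ and $t-5/2$. Hence
\[
Q_1(Z_1),\,Q_2(Z_2)\le1/3,\qquad Q_1(Z_2),\,Q_2(Z_1)\ge1.
\]
Two nonnegative quadratic forms on $\R^2$ satisfying these inequalities are
linearly independent. They therefore have no common null vector. The $Q_i$ are
bounded, so by compactness $Q_1(\theta)+Q_2(\theta)\ge c>0$, and there is a linear
combination $H$ of $Q_1,Q_2$, with bounded coefficients, such that $HQ_1$ and
$HQ_2$ have means $1$ and $-1$ over the circle. Define periodic functions $F_i$,
bounded in $C^2$, by
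\[
F_1'=1+HQ_2,\qquad F_2'=1-HQ_1,\qquad F_i(0)=0.
\]
Then $Q_1F_1'+Q_2F_2'=Q_1+Q_2$. Regard $F_i$ as a function of the angle of
$Z\in\R^2$. After decreasing $v$ we obtain
\begin{equation}\label{drift}
\sum_{i=1,2}\big(F_i(Z)-F_i(A_iZ)\big)\ge c\eta/2\qquad(Z\ne0).
\end{equation}

Let $\pi(A)f:=f\circ A^{-1}$, a unitary representation on $L^2(\R^2)$, and let
$\|f\|=1$. Integrating \eqref{drift} against $|f|^2$ gives $d_1+d_2\ge c'\eta$,
where $d_i:=\|\pi(A_i)f-f\|$. Put $f_1:=(f+\pi(A_1)f)/2$ and
$d_3:=\|\pi(A_2)f_1-f_1\|$. Then $d_2\le d_1+d_3$, and the parallelogram identity
gives
\[
\Big\|\frac{1+\pi(A_2)}2\,\frac{1+\pi(A_1)}2f\Big\|^2
=1-\frac{d_1^2+d_3^2}4\le e^{-2c_0\eta^2}.
\]
The blocks are independent and all other factors are unitary, so
$\|\EE\,\pi(T)\|\le e^{-c_0\eta^2M}$. Finally, for $f=\pi^{-1/2}e^{-|Z|^2/2}$ one
computes $(\pi(T)f,f)=2/(\|T\|+\|T\|^{-1})\ge\|T\|^{-1}$.
\end{proof}

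\begin{Lemma}\label{green}
Let $J_{-2},\dots,J_2$ be consecutive intervals of length $X\ge1$, and let
$|V|\le1$. Suppose that $-\partial_t^2-V$, with Dirichlet conditions on their
union, has an inverse $G$. If the transfer matrices across $J_{\pm1}$ have norm at
least $\Theta$, then
$\|\chi_{J_{\pm2}}G\chi_{J_0}\|\le C(X/\Theta)^{1/2}\|G\|^2$.
\end{Lemma}

\begin{proof}
Let $Y=(y,y')$ be a nonzero real solution on $J_1$, and let $m_-,m_+$ be the
minimum and maximum of $|Y|$ there. Any other solution has the form
$Z=\alpha_1Y+\alpha_2Y^\perp/|Y|^2$, where the Wronskian $\alpha_2$ is constant.
Differentiating gives $|\alpha_1'|\le2|\alpha_2|/|Y|^2$. If $|Z|=1$ at the left
end, then $|\alpha_1|\le1/m_-$ there and $|\alpha_2|\le m_+$. Thus
$|Z|\le4X(m_+/m_-)^2$ on $J_1$, which shows that $m_-\le2(X/\Theta)^{1/2}m_+$.
Also $m_+\le C\|y\|_{J_1}$, because $|V|\le1$ and $X\ge1$.

Take real $f$ supported in $J_0$ and $\tilde f$ supported in $J_2$. By Green's
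identity, $(Gf,\tilde f)$ is, up to sign, the Wronskian of $Gf$ and $G\tilde f$ on
$J_1$. Evaluate it where $|(Gf,(Gf)')|$ is smallest. This gives
$|(Gf,\tilde f)|\le C(X/\Theta)^{1/2}\|Gf\|\|G\tilde f\|$. The case of $J_{-2}$ is
symmetric.
\end{proof}

\paragraph*{Estimates in boxes}
A \emph{box} is a product of open intervals. Let $w\ge1$ and
$z\in I:=[1/2,1025]$. In a bounded box $\Lambda$, let
\[
P_\Lambda(z):=-w^{-2}\diiv a\nabla-z\,as
\]
with Dirichlet conditions, and let $G_\Lambda(z)$ be its inverse. Norms involving
$G_\Lambda(z)$ are understood to be infinite when the inverse does not exist. In
the next two lemmas the constants depend only on $d$, the bounds for $a$, and an
upper bound for $s\ge0$.

\begin{Lemma}\label{wegner}
Let $s=s_*+\eta\sum_{m=1}^N\zeta_m\varphi_m$, where $s_*$ is deterministic,
$\sum_m\varphi_m=1$ on $\Lambda$, and the $\zeta_m$ are independent and uniform on
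$[0,1]$. Then for $0<p\le1$,
\[
\PP\big(\|G_\Lambda(z)\|\ge1/p\big)\le Cw^d|\Lambda|Np/\eta.
\]
\end{Lemma}

\begin{proof}
Let $E_k(\zeta)$ be the $k$th eigenvalue of $P_\Lambda(z)$. By comparison with the
Dirichlet Laplacian of the box, $E_k>1$ for $k>Cw^d|\Lambda|$. Subtracting $t$ from
every $\zeta_m$ increases $E_k$ by at least $c\eta t$. With $t=3p/(c\eta)$, this
translation maps $\{E_k\ge-p\}\cap[t,1]^N$ into $\{E_k>p\}$. Hence
$\PP(|E_k|\le p)\le Nt$. Sum over $k$.
\end{proof}

Fix $\ell\ge1/w$. The \emph{cell} $m\in\Z^d$ is $\ell(m+[0,1)^d)$, its indicator is
$\chi_m$, and $|m|$ denotes the maximum norm. From now on boxes are made of cells.
A \emph{layer} of a box is the set of its cells with a given value of one
coordinate $m_i$.

\begin{Lemma}\label{cut}
Let $\Lambda$ be a box.
\begin{enumerate}
\item[(a)] Let $\varrho(m)$ be either $|m-n|$ or $|m_i-t|$, and let $L\ge1$. Let
$U_0$, $U$, $\Lambda'$ consist of the cells of $\Lambda$ with $\varrho=0$,
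$\varrho=L$, $\varrho\le L$ respectively, and suppose $\Lambda'$ is bounded. If
$u\in H^1(\Lambda')$ solves $P(z)u=0$ in $\Lambda'$ and vanishes on
$\partial\Lambda\cap\partial\Lambda'$, then, whenever $G_{\Lambda'}(z)$ exists,
\[
\|u\|_{U_0}\le C\|\chi_UG_{\Lambda'}(z)\chi_{U_0}\|\,\|u\|_U.
\]
\item[(b)] If $G=G_\Lambda(z)$ exists, and $f,\tilde f$ are supported on opposite
sides of a layer $U$, then $|(Gf,\tilde f)|\le C\|Gf\|_U\|G\tilde f\|_U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $P[\cdot,\cdot]$ be the bilinear form of $P(z)$. Take a cutoff $\phi$ with
$|\nabla\phi|\le C/\ell$, which varies only in the middle third of the thickness of
$U$. If $u$ and $\tilde u$ solve the homogeneous equation in $U$ and vanish on
$\partial\Lambda$, the Caccioppoli inequality and $w\ell\ge1$ give
\[
|P[\phi u,\tilde u]-P[u,\phi\tilde u]|
=w^{-2}\Big|\int a\nabla\phi\cdot(u\nabla\tilde u-\tilde u\nabla u)\Big|
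\le C\|u\|_U\|\tilde u\|_U.
\]
For (a), take $\phi=1$ on $\{\varrho<L\}$, $\phi=0$ beyond $U$, and
$\tilde u=G_{\Lambda'}\tilde f$ with $\tilde f$ supported in $U_0$. For (b), take
$u=Gf$, $\tilde u=G\tilde f$, with $\phi=1$ on the side of $\tilde f$ and $\phi=0$
on the side of $f$. In both cases the left side equals $|(u,\tilde f)|$.
\end{proof}

For a cell $n$ of $\Lambda$, let $\Lambda_L(n)$ consist of the cells of $\Lambda$
with $|m-n|\le L$, and $U$ of those with $|m-n|=L$. Put
\[
g_L(n,\Lambda;z):=C_1L^d\,\|\chi_UG_{\Lambda_L(n)}(z)\chi_n\|.
\]
We fix $C_1$ so large that, when $g_L$ is finite, Lemma \ref{cut}(a) gives
\begin{equation}\label{step}
\|\chi_nu\|\le g_L(n,\Lambda;z)\max_{|m-n|=L}\|\chi_mu\|.
\end{equation}

\paragraph*{Construction of $B$}
Let $S:=s_{\max}+1$, and let $\kappa\le1$ be a power of two with
$1025\kappa^2(S+3)\le v$. Define
\[
w_j:=32^j,\qquad h_j:=\kappa/w_j,\qquad
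\gamma_j:=\gamma(32w_j)/w_j+j^{-2}.
\]
Level $j$ will treat the frequencies $\omega\in[w_j,32w_j]$, that is,
$z=\omega^2/w_j^2\in[1,1024]$. Condition \ref{cond} and the monotonicity of
$\gamma$ give $\sum\gamma_j<\infty$. Choose $1\le j_1<j_2<\cdots$ with
$\sum_{j\ge j_\nu}\gamma_j\le16^{-\nu}/200$. The levels $j_\nu\le j<j_{\nu+1}$ form
the $\nu$th \emph{group}. For such $j$, let $N_j$ and $M_j$ be the powers of two
with
\[
16^\nu\gamma_j\le N_j^{-1}<2\cdot16^\nu\gamma_j,\qquad
8^\nu j\le M_j<2\cdot8^\nu j.
\]
Put $\delta':=\delta/(3d)$, $\delta_j:=2^{-\nu}\delta'$ and $\ell_j:=M_jN_jh_j$.
The sum of $N_j^{-1}$ over a group is at most $1/100$. The length $\ell_j\le1$ is a
power of two, and $w_j\ell_j\le2^{1-\nu}j/\gamma_j$. It follows that
\begin{equation}\label{par}
w_j\ell_j\le j^3,\qquad
\frac{w_j\ell_j}{\log w_j}\to\infty,\qquad
\frac{\delta_j^2M_j}{\log w_j}\to\infty,\qquad
\frac{\ell_j\gamma(32w_j)}{\log w_j}\to0.
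\end{equation}

The blocks of level $j$ are the intervals $h_j(kN_j+[0,3])$, $k\in\Z$. Each
interval $\ell_j[m,m+1]$ contains $M_j$ of them. Inside any interval of length
$h_j$, the blocks of the higher levels $j'$ of the same group cover a length of at
most
\[
\sum_{j'}3h_{j'}\Big(\frac{h_j}{N_{j'}h_{j'}}+2\Big)
\le\Big(\frac3{100}+\frac6{31}\Big)h_j<\frac{h_j}4.
\]
Only finitely many such blocks meet the interval. We can therefore equip each block
of level $j$ with two continuous bumps, in the variable $x/h_j$, that vanish on all
higher blocks of the same group. We do this $1$-periodically. At any point, at most
one bump of each group is nonzero. For $i=1,\dots,d$ let
\begin{equation}\label{b}
b_i(x):=\sum_{j\ge j_1}\Big(\delta_j\sum_{\psi\text{ of level }j}\xi_{i,\psi}\psi(x)
+\frac{\delta'}{j^2}\sum_{m\in\Z}\zeta'_{i,j,m}\big(1-|x/\ell_j-m|\big)_+\Big).
\end{equation}
The $\xi$ are uniform on $\{0,1\}$ and the $\zeta'$ are uniform on $[0,1]$. They
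are repeated with period $1$ in $x$ and are otherwise independent. Summed by
groups, the series converges uniformly, and $0\le b_i\le3\delta'$. Thus
\[
B(x):=b_1(x_1)+\dots+b_d(x_d)
\]
is continuous and periodic, and $0\le B\le\delta$. The next lemma selects a
realization. At level $j$ we write $w=w_j$ and use cells of side $\ell=\ell_j$.

\begin{Lemma}\label{init}
Almost every $B$ has the following property. Let $a$ be as in Assumption
\ref{ass}, let $s-B$ be uniformly H\"older continuous with values in $[0,S]$, and
let $A'>0$. There are integers $L_0\ge2$ and $j_0$ such that
\[
g_{L_0}(n,\Lambda;z)\le w^{-A'}\|G_{\Lambda_{L_0}(n)}(z)\|^2
\]
for all $j\ge j_0$, all $z\in I$, all boxes $\Lambda\subset\Omega$ and all cells
$n$ of $\Lambda$. These integers depend on $a$ and $s-B$ only through their bounds,
H\"older exponent and H\"older norms.
\end{Lemma}

\begin{proof}
Fix a rational $\tau\in(0,1/8]$ and an integer $q\ge1$. Put
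\[
N_0:=\lceil2(d+3)/\tau\rceil,\qquad L_0:=(4q+6)(N_0+1).
\]
Constants may depend on these numbers, and $j$ is large.

\emph{Step 1: one slab with frozen background.} Let $\Lambda'$ be a box with at
most $2L_0+1$ cells on each side. A \emph{slab} in direction $i$, centered at $t$,
consists of five layers $|m_i-t|\le2$ of $\Lambda'$. Let $U_0$ be its middle layer
and $U$ the union of its two outer layers. For $z\in I$ and $\sigma\in[0,S]$, let
$G_*$ be the Dirichlet inverse in the slab of
\[
P_*:=-w^{-2}\Delta-z(\sigma+B).
\]
Call the slab \emph{opaque} for $(z,\sigma)$ if
\[
\|G_*\|\le w^\tau\quad\text{and}\quad\|\chi_UG_*\chi_{U_0}\|\le w^{-2\tau}.
\]
Condition on all variables in \eqref{b} other than those of level $j$ in direction
$i$. We claim that the slab fails to be opaque with probability at most
$w^{-\tau/2}$.

Lemma \ref{wegner}, applied to the six variables $\zeta'_{i,j,m}$ that affect the
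slab, gives $\PP(\|G_*\|>w^\tau)\le Cj^{3d+2}w^{-\tau}$. By separation of
variables, $P_*$ is the orthogonal sum of the operators
\[
-w^{-2}\partial_i^2-zb_i+\mu,
\]
where $\mu\ge-z(S+1)$ runs over the Dirichlet eigenvalues of the transverse part.
These eigenvalues are fixed by the conditioning, and $\chi_U,\chi_{U_0}$ respect
the decomposition.

If $\mu\ge z+1$, the maximum principle bounds the one dimensional Green function by
$\frac w2e^{-w|x-y|}$. Its norm from $U_0$ to $U$ is then at most
$e^{-w\ell}\le w^{-1}$, by \eqref{par}. There are at most $Cj^{3d}$ other values of
$\mu$. For these, in the variable $x_i/h_j$, the operator is
$\kappa^{-2}(-\partial^2-V)$ with $V=\kappa^2(zb_i-\mu)$, and $|V|\le v$ for every
realization. Condition also on the $\zeta'$, and apply Lemma \ref{growth} with
$\eta=\kappa^2z\delta_j$ and $M=M_j$. By Markov's inequality and \eqref{par}, the
transfer matrix across a given layer has norm less than $w^4$ with probability at
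most $w^4\exp(-c\delta_j^2M_j)\le w^{-1}$. If this happens for none of these $\mu$
in the layers $t\pm1$, and if $\|G_*\|\le w^\tau$, then Lemma \ref{green} gives
\[
\|\chi_UG_*\chi_{U_0}\|\le\max\big(w^{-1},Cj^{3/2}w^{-2+2\tau}\big)\le w^{-2\tau}.
\]
This proves the claim.

\emph{Step 2: all frozen backgrounds.} Let $n$ be a cell of $\Lambda'$, and suppose
that $\Lambda'$ reaches the layer $n_i\pm L_0$, for one choice of sign. For
$k=1,\dots,N_0$, the $k$th \emph{run} consists of the $4q+1$ slabs whose centers
are within $2q$ of $t_k:=n_i\pm(4q+6)k$. These slabs lie strictly between the
layers $n_i$ and $n_i\pm L_0$. Centers in different runs are at least six cells
apart, and $\Lambda'$ is much shorter than the period. So different runs are
conditionally independent. The probability that every run contains a slab that is
not opaque is at most
\[
\big((4q+1)w^{-\tau/2}\big)^{N_0}\le Cw^{-d-3}.
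\]
Modulo periods there are at most $C\ell^{-d}\le Cw^d$ choices of
$(n,\Lambda',i,\pm)$. There are at most $Cw^2$ pairs $(z,\sigma)$ in the grid
$w^{-1}\Z^2$. Since $\sum_jw_j^{-1}<\infty$, almost surely the following holds for
all large $j$: for each of these choices, some run consists entirely of opaque
slabs. We take $B$ for which this is true for all $\tau$ and $q$.

\emph{Step 3: the true coefficients.} Let $\alpha\le1$ be a H\"older exponent for
$a$ and $s-B$. Choose $\tau<\alpha/4$ and $q$ with $\tau q>A'$. Let
$\Lambda'=\Lambda_{L_0}(n)$ and fix a point $x_*\in\Lambda'$. Choose a grid pair
within $1/w$ of $(z,(s-B)(x_*))$ in each coordinate, and let $P_*$ be the
corresponding operator.

Give $H^1_0$ the norm $(w^{-2}\|\nabla u\|^2+\|u\|^2)^{1/2}$. In every slab, the
norm of $P(z)-a(x_*)P_*$ from $H^1_0$ to its dual is at most
$C(\ell^\alpha+w^{-1})\le w^{-4\tau}$. In an opaque slab, the norm of $G_*$ from
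the dual to $H^1_0$ is at most $Cw^\tau$. To see this, write
$P_*=R^{-1}-V_*$ with $R=(1-w^{-2}\Delta)^{-1}$ and $V_*$ bounded, so that
$G_*=R+RV_*R+RV_*G_*V_*R$. A Neumann series now shows that $P(z)$ is invertible in
the slab, and that its inverse is within $Cw^{-2\tau}$ of $G_*/a(x_*)$. By Lemma
\ref{cut}(a), any $u\in H^1_0(\Lambda')$ solving $P(z)u=0$ in an opaque slab
centered at $t$ satisfies
\begin{equation}\label{slab}
\|u\|_{\{m_i=t\}}\le w^{-\tau}\max_\pm\|u\|_{\{m_i=t\pm2\}}.
\end{equation}

We may assume that $G=G_{\Lambda'}(z)$ exists. Let $m'$ be a cell of $\Lambda'$
with $m'_i=n_i\pm L_0$, and take an opaque run between $n$ and $m'$, centered at
$t_k$. For $f$ supported in the cell $n$, iterating \eqref{slab} $q$ times gives
$\|Gf\|_{\{m_i=t_k\}}\le w^{-\tau q}\|G\|\|f\|$. Lemma \ref{cut}(b) then gives
$\|\chi_{m'}G\chi_n\|\le Cw^{-\tau q}\|G\|^2$. Summing over the boundedly many $m'$
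finishes the proof.
\end{proof}

\paragraph*{Induction on scales}
Fix $B$ as in Lemma \ref{init}, and let $s=s_0+B+\varepsilon W$. Probabilities now
refer to $W$. At level $j$ we condition on all variables in \eqref{W} except those
with $2^{-k}=\ell$. The bounds below are uniform in this conditioning. Boxes
separated by at least one cell are then independent. Put $D:=d+\beta+1$. Since
$\ell\ge1/w$, Lemma \ref{wegner} gives, for large $j$,
\begin{equation}\label{weg}
\PP\big(\|G_{\Lambda_L(n)}(z)\|\ge1/p\big)\le w^DL^{2d}p\qquad(z\in I,\ 0<p\le1).
\end{equation}

Let $A:=16D$, and take $L_0$ from Lemma \ref{init} with $A'=5A$. Both $L_0$ and
$j_0$ can be chosen independently of $W$. Define $e_0:=A$ and
\[
Y_k:=2^{k+5},\qquad L_{k+1}:=Y_kL_k,\qquad e_{k+1}:=(Y_k-8)e_k,\qquad
p_k:=w^{-A(3/2)^k}.
\]
Then $e_k\ge24^kA$ and $e_k\ge AL_k/(2L_0)$. Also $\log L_k=O((k+1)^2)$. Hence for
any fixed $C$, after increasing $j_0$,
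\begin{equation}\label{absorb}
CL_{k+2}^{4d}\le w^{(3/2)^k}\qquad\text{for all }j\ge j_0,\ k\ge0.
\end{equation}

\begin{Lemma}\label{msa}
For $j\ge j_0$, $k\ge0$, $z\in I$, every box $\Lambda\subset\Omega$ and every cell
$n$ of $\Lambda$,
\[
\PP\big(g_{L_k}(n,\Lambda;z)>w^{-e_k}\big)\le p_k.
\]
\end{Lemma}

\begin{proof}
For $k=0$, combine Lemma \ref{init} with \eqref{weg} for $p=w^{-2A}$. Assume the
statement for $k$. Write $l=L_k$, $L=L_{k+1}$, $\Lambda'=\Lambda_L(n)$ and
$G=G_{\Lambda'}(z)$. Call a cell $m$ of $\Lambda'$ \emph{bad} if
$g_l(m,\Lambda';z)>w^{-e_k}$. Discard the event that two bad cells are at distance
at least $3l$, and the event $\|G\|\ge w^{2e_k}$. By independence, \eqref{weg} and
\eqref{absorb}, their total probability is at most
\[
(3L)^{2d}p_k^2+w^DL^{2d}w^{-2e_k}\le w^{D+(3/2)^k}p_k^2\le p_{k+1}.
\]

Outside these events there is $R\in[0,L-3l]$ such that every bad cell satisfies
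$R\le|m-n|\le R+3l$. The function $F(m,m'):=\|\chi_mG\chi_{m'}\|$ is symmetric. If
$m$ is not bad and $|m-m'|>l$, then \eqref{step} gives
\[
F(m,m')\le w^{-e_k}\max_{|m''-m|=l}F(m'',m').
\]
Start from $m=n$ and $|m'-n|=L$. Apply this inequality $\lfloor R/l\rfloor$ times
in the first argument and $\lfloor(L-R-3l)/l\rfloor$ times in the second. It is
never applied at a bad cell, and the two arguments stay at least $3l$ apart. There
are at least $Y_k-5$ steps, so
\[
F(n,m')\le w^{-(Y_k-5)e_k}\|G\|\le w^{-(Y_k-7)e_k}.
\]
Summing over $m'$ and using \eqref{absorb}, we get
$g_L(n,\Lambda;z)\le w^{-(Y_k-8)e_k}$.
\end{proof}

To treat all frequencies at once we use an elementary fact. There is an absolute
$\theta>0$ such that a subharmonic function which is at most $0$ in $\{|z|<2\}$,
and at most $-1$ on a subset of $[-1,1]$ of measure at least $1$, is at most
$-\theta$ at the origin. One proves this by bounding the function by harmonic
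measure in the two half discs and averaging over $|z|=1/2$. Fix $k_1$ with
$16^{k_1}\theta\ge2$. Call a cell $n$ of $\Omega$ \emph{$(k,z)$-singular} if
$g_{L_k}(n,\Omega;z)>w^{-\theta e_k/2}$.

\begin{Lemma}\label{two}
Let $j\ge j_0$ and $k\ge k_1$. Let $\mathcal E(j,k,n)$ be the event that, for some
$z\in[1,1024]$ and some $m$ with $3L_k\le|m-n|\le L_{k+2}$, both $n$ and $m$ are
$(k,z)$-singular. Then $\mathcal E(j,k,n)$ is contained in an event of probability
at most $p_k^{1/4}$.
\end{Lemma}

\begin{proof}
Write $L=L_k$ and $r=p_k^{1/2}$. Let $\Sigma_m$ be the Dirichlet spectrum of
$w^{-2}\LL$ in $\Omega_L(m)$. By Lemma \ref{msa} and Fubini's theorem, the set
\[
\{z\in I:\ g_L(m,\Omega;z)>w^{-e_k}\}
\]
has measure at most $r$, except on an event of probability $Cr$. Suppose that it
does, and let $z\in[1,1024]$ satisfy $\dist(z,\Sigma_m)\ge3r$. We have
$G(z')=(w^{-2}\LL-z')^{-1}K$. So $\log g_L(m,\Omega;\cdot)$ is subharmonic in the
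complex disc of radius $2r$ around $z$, and there $g_L\le CL^d/r\le1/p_k$. The fact
above gives
\[
g_L(m,\Omega;z)\le p_k^{-1}w^{-\theta e_k}\le w^{-\theta e_k/2}.
\]

Apart from events of probability $Cr$, the cells $n$ and $m$ can therefore both be
singular only if some $z'\in\Sigma_n\cap I$ is within $6r$ of $\Sigma_m$. In that
case $\|G_{\Omega_L(m)}(z')\|\ge1/(Cr)$. The set $\Sigma_n\cap I$ has at most
$w^DL^d$ points, and it is independent of the medium in $\Omega_L(m)$. Use
\eqref{weg} and sum over $m$. The total probability is at most
$Cw^{2D}L_{k+2}^{4d}\,r$, which is at most $p_k^{1/4}$ by \eqref{absorb}.
\end{proof}

\paragraph*{Decay of the modes}
Consider the triples with $j\ge j_0$, $k\ge k_1$ and $|n|\le p_k^{-1/(8d)}$. The
sum of the probabilities in Lemma \ref{two} over these triples is at most
$C\sum_{j,k}p_k^{1/8}<\infty$. Almost surely, only finitely many of the events
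$\mathcal E(j,k,n)$ occur. Fix such a realization.

Let $u$ solve $\LL u=\omega^2u$ with the boundary condition, where
$\omega\in[w,32w]$, and let $z=\omega^2/w^2$. Suppose that $n$ is $(k,z)$-singular
and that $\mathcal E(j,k,n)$ does not occur. Let $6L_k\le|m-n|\le6L_{k+1}$.
Starting at $m$, apply \eqref{step} at scale $L_k$ a total of
$\lfloor|m-n|/(2L_k)\rfloor\ge|m-n|/(4L_k)$ times. Every cell visited is at a
distance between $3L_k$ and $L_{k+2}$ from $n$, so it is not singular. With
$c_*:=\theta A/(16L_0)$ we obtain
\begin{equation}\label{decay}
\|\chi_mu\|\le w^{-c_*|m-n|}\max_{|m'-n|\le2|m-n|}\|\chi_{m'}u\|.
\end{equation}
In Euclidean distance this is decay at a rate of at least
$c_*\log w/(\sqrt d\,\ell)$. By the last relation in \eqref{par}, we may increase
$j_0$ deterministically so that this rate exceeds $\gamma(32w)\ge\gamma(\omega)$.

\emph{Proof of (i).} Every cell of the unit cube has $|n|\le w\le p_k^{-1/(8d)}$.
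So for all sufficiently large $j$, none of the events $\mathcal E(j,k,n)$ occurs.
Given a mode $u$ at such a level, choose $n$ maximizing $\|\chi_nu\|$. By
\eqref{step}, $g_{L_k}(n,\Omega;z)\ge1$, so $n$ is singular for every $k$. Thus
\eqref{decay} holds whenever $|m-n|\ge6L_{k_1}$, and
\[
\|\chi_mu\|\le w^{6c_*L_{k_1}-c_*|m-n|}\|u\|\qquad\text{for all }m.
\]
There are at most $w^d$ cells, and summing gives \eqref{loc} with $x_u$ the center
of the cell $n$. The remaining modes have bounded frequency, and they satisfy
\eqref{loc} after increasing $C$.

\emph{Proof of (ii).} Take $\omega_*=w_{j_0}$. We use the generalized
eigenfunction expansion for acoustic operators with bounded measurable coefficients
\cite{KKS}: the spectral measure of $\LL$ is carried by the set of $\lambda$ for
which $\LL u=\lambda u$ has a nonzero weak solution $u\in H^1_{\rm loc}(\R^d)$
whose local $L^2$ norms grow at most polynomially. Let $u$ be such a solution with
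$\lambda=\omega^2\ge\omega_*^2$, and choose a cell with $\chi_nu\ne0$. Since
$e_k\ge AL_k/(2L_0)$, the polynomial bound and \eqref{step} force $n$ to be
$(k,z)$-singular for all large $k$. For large $k$ the event $\mathcal E(j,k,n)$
does not occur. So \eqref{decay} holds for all distant $m$, and $u$ decays at the
stated rate. In particular $u\in L^2$. The spectral measure on
$[\omega_*^2,\infty)$ is therefore carried by the eigenvalues, which are countable.
\qed

\subsection{The Optimal Rate: Proof of Theorem \ref{thm2}}

\paragraph*{Sufficiency}
A bounded convex domain is the image of $(0,1)^d$ under a bi-Lipschitz map, say
with Lipschitz constant $C_0$. The rate $C_0\gamma$ satisfies Condition \ref{cond},
so Theorem \ref{thm1} gives a $C_0\gamma$-localized medium in the cube. Changing
variables in $\int a\nabla u\cdot\nabla u$ and $\int K^{-1}u^2$ produces a medium
in $\Omega$ with the same frequencies, whose modes are the transported ones. This
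medium is $\gamma$-localized.

\paragraph*{Necessity}
We use a theorem of Beurling \cite[Chapter VII]{Ko}: if $\mu$ is a finite complex
measure on $\R$ such that
\[
\int_1^\infty\frac{\log|\mu|([X,\infty))}{X^2}\,dX=-\infty,
\]
and if its Fourier transform vanishes on an interval, then $\mu=0$.

Let the medium be $\gamma$-localized. Let $u_n$ be an orthonormal basis of modes
for the scalar product $\langle\cdot,\cdot\rangle$ of $L^2(K^{-1}dx)$, with
frequencies $\omega_1\le\omega_2\le\cdots$. By the min--max principle,
$\omega_n\ge cn^{1/d}$. Let $f,\tilde f$ be the indicators of two balls in $\Omega$
at a distance greater than $2r>0$ from each other. Put
\[
c_n:=\langle f,u_n\rangle\langle u_n,\tilde f\rangle,\qquad
\mu:=\frac12\sum_nc_n(\delta_{\omega_n}+\delta_{-\omega_n}).
\]
One of the two balls is at distance at least $r$ from the center of $u_n$. Hence
$|c_n|\le C(1+\omega_n)^Ce^{-r\gamma(\omega_n)}$. Since $\gamma$ is nondecreasing
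and $\gamma(\omega)/\log\omega\to\infty$, it follows that
\[
|\mu|([X,\infty))\le Ce^{-r\gamma(X)/2}.
\]

The Fourier transform of $\mu$ is $\langle\cos(t\sqrt\LL)f,\tilde f\rangle$. It
vanishes for small $|t|$, because waves propagate at finite speed in every medium.
If Condition \ref{cond} failed, Beurling's theorem would give $\mu=0$. But $\Omega$
is connected, so the lowest eigenvalue is simple and has a positive eigenfunction.
Thus $\mu(\{\omega_1\})=c_1/2>0$, a contradiction. \qed

\subsection{Homogenization for All Times: Proof of Theorem \ref{thm3}}

Let $u_n$ be a real orthonormal basis of modes as above, with centers $x_n$. We may
assume $\|\nabla\phi\|_{L^\infty}\le1$. Both families $K^{-1/2}u_n$ and
$\omega_n^{-1}a^{1/2}\nabla u_n$ are orthonormal in $L^2(dx)$.

\begin{Lemma}\label{diag}
If $(f_n)$ is either family and $c\in\ell^2$, then
\[
\Big\|\sum_{\omega_n\ge\omega_c}c_n\big(\phi-\phi(x_n)\big)f_n\Big\|
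\le C\,\frac{\log^3\omega_c}{\omega_c}\,\|c\|_{\ell^2}.
\]
\end{Lemma}

\begin{proof}
First restrict the sum to $2^k\le\omega_n<2^{k+1}$, where $k\ge1$. There are at
most $C2^{kd}$ terms. Let $r=C_2k^32^{-k}$. If $C_2$ is large, then \eqref{loc} and
the Caccioppoli inequality give
\[
\|f_n\|_{\{|x-x_n|\ge r\}}\le C2^{-k(d+1)}.
\]
Divide $\R^d$ into cubes $Q$ of side $r$ with centers $x_Q$, and put
$f_Q:=\sum_{x_n\in Q}c_nf_n$. By orthonormality, replacing $\phi(x_n)$ with
$\phi(x_Q)$ changes the sum by at most $Cr\|c\|$ in norm. It remains to bound
$\sum_Q(\phi-\phi(x_Q))f_Q$. The tripled cubes $3Q$ have bounded overlap, so the
restrictions of these terms to $3Q$ contribute at most
$Cr(\sum_Q\|f_Q\|^2)^{1/2}\le Cr\|c\|$. The remaining parts contribute at most
$C2^{-k(d+1)}\sum|c_n|\le C2^{-k}\|c\|$. Now sum over
$k\ge\lfloor\log_2\omega_c\rfloor$.
\end{proof}

Write $u=\sum\alpha_n(t)u_n$ and
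\[
\mathcal U:=(K^{-1/2}\partial_tu,\ a^{1/2}\nabla u)=\sum_n\mathcal U_n,\qquad
\mathcal U_n:=(\alpha_n'K^{-1/2}u_n,\ \alpha_na^{1/2}\nabla u_n).
\]
The $\mathcal U_n$ are orthogonal, and
$\|\mathcal U_n\|^2=(\alpha_n')^2+\omega_n^2\alpha_n^2$ does not depend on $t$. Let
$\eta=\omega_c^{-1}\log^3\omega_c$. By Lemma \ref{diag}, $\phi\,\mathcal U^{\rm hi}$
is within $C\eta\|\mathcal U\|$ of
$\sum_{\omega_n\ge\omega_c}\phi(x_n)\mathcal U_n$, which is orthogonal to
$\mathcal U^{\rm lo}$. Hence, uniformly in $t$,
\[
(\phi\,\mathcal U^{\rm hi},\mathcal U^{\rm lo})=O(\eta)E_1[u],\qquad
E_\phi[u^{\rm hi}](t)=\sum_{\omega_n\ge\omega_c}\phi(x_n)\|\mathcal U_n\|^2
+O(\eta)E_1[u].
\]
The last sum is constant in time. The theorem follows from the identity
\[
E_\phi[u]=E_\phi[u^{\rm lo}]+E_\phi[u^{\rm hi}]
+2(\phi\,\mathcal U^{\rm hi},\mathcal U^{\rm lo}).
\]
\qed

\section{Examples}\label{s4}

\begin{Example}[The shortest localization length]
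The rate $\gamma(\omega)=\omega/(\log\omega)^p$ satisfies Condition \ref{cond}
exactly when $p>1$. The corresponding localization length $1/\gamma$ is of the
order of $(\log\omega)^p$ wavelengths. In particular, no medium in a bounded domain
localizes all of its modes at the scale of one wavelength.
\end{Example}

\begin{Example}[Density]
Every continuous isotropic medium on $[0,1]^d$ is a uniform limit of Lipschitz
media. Letting $\delta,\varepsilon\to0$ in Theorem \ref{thm1}, we see that it is
also a uniform limit of continuous $\gamma$-localized media, for any $\gamma$
satisfying Condition \ref{cond}.
\end{Example}

\begin{Example}[A half-line of dense point spectrum]
Take $\Omega=\R^d$ and $a=s_0=1$. The medium is $\Z^d$-stationary, has finite range
of dependence, and has contrast at most $1+\delta+\varepsilon$. Almost surely, for
each $t\in[0,1]$, there are arbitrarily large cubes on which $W$ is arbitrarily
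close to $t$. By Weyl's criterion, the spectrum of $\LL$ contains that of the
periodic medium $s=1+B+\varepsilon t$, and in particular its periodic eigenvalues
$\lambda_n(t)$. These are continuous in $t$. The min--max principle gives
$\lambda_n(1)\le\lambda_n(0)/(1+\varepsilon/2)$, and Weyl's law gives
$\lambda_{n+1}(0)/\lambda_n(0)\to1$. So the spectrum contains a half-line. By
Theorem \ref{thm1}(ii), eigenvalues with exponentially decaying modes are dense in
a half-line.
\end{Example}

\section{Conclusion and Further Remarks}\label{s5}

A continuum of scales can stop all high frequency sound, in every dimension and at
any contrast. The picture invoked in \cite{OZ} is thus realized arbitrarily close
to every continuous isotropic medium in a cube, and there it justifies a finite
dimensional description of energy transport for all times. The only limit on the
rate of localization comes from the finite speed of propagation.

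The function $B$ is designed for the purpose, and its layered form is used in Step
1 of Lemma \ref{init}. We do not claim that the field $W$ alone localizes high
frequencies. We have not determined how much H\"older regularity is compatible with
the localization of all modes at a slower rate, and Theorem \ref{thm1} says nothing
about the spectrum below $\omega_*^2$. For the equations of elasticity and for
Maxwell's equations, polarization prevents the separation of variables in Step 1,
and a different initial estimate would be needed.

\end{document}
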